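\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{question}{Question}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fA}{\mathfrak A}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}

\begin{document}
\title{Two-dimensional Artin groups are hierarchically hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every two-dimensional Artin group, and in particular every Artin group of large type, is a hierarchically hyperbolic group. The associated Coxeter group need not be hyperbolic. It follows that these groups have finite asymptotic dimension, are semihyperbolic, and are quasi-isometric to CAT(0) cube complexes.

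The proof uses closest-point projections in the Deligne complex. Each Euclidean triangle of the presentation graph contributes a family of non-parabolic ``twists'', and these account for the flats that the triangle creates.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Hierarchical hyperbolicity of Artin groups}
In a \emph{hierarchically hyperbolic group} (HHG), as defined by Behrstock--Hagen--Sisto \cite{BHS1,BHS2}, the word metric can be recovered from projections to a family of hyperbolic spaces. Braid groups and right-angled Artin groups are examples, which suggests the following problem (see \cite{CW,HMS}).

\begin{question}
Is every Artin group hierarchically hyperbolic?
\end{question}

The groups of types $B_n$, $\widetilde A_n$ and $\widetilde C_n$ inherit the property from braid groups and mapping class groups, in which they have finite index (see \cite{CC}). The property also passes to graph products \cite{BR}. The main further result is due to Hagen--Martin--Sisto \cite{HMS}. It covers the Artin groups that are both of \emph{large type} (all labels are at least $3$) and of \emph{hyperbolic type} (the Coxeter group is hyperbolic). Those authors suggested that the label $2$ could be allowed for two-dimensional groups of hyperbolic type. We treat all two-dimensional groups.

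\begin{thmA}\label{main}
Every two-dimensional Artin group is a colourable hierarchically hyperbolic group.
\end{thmA}

Here $A_\Gamma$ is \emph{two-dimensional} if the labels $p,q,r$ of each triangle of the presentation graph $\Gamma$ satisfy $1/p+1/q+1/r\le1$. Thus $\Gamma$ may contain squares with all labels $2$, and triangles labelled $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. The theorem includes all groups of large type and the affine group of type $\widetilde G_2$. Its analogue for Coxeter groups is false: by Cashen--Chu--Tao \cite{CCT}, a Coxeter group with a $(3,3,3)$ or $(2,3,6)$ triangle is not an HHG.

\begin{corA}\label{consequences}
Every two-dimensional Artin group:
\begin{enumerate}
\item has finite asymptotic dimension \cite[Theorem A]{BHS3};
\item acts properly and coboundedly on an injective metric space, and is semihyperbolic \cite{HHP};
\item is quasi-isometric to a finite-dimensional CAT(0) cube complex \cite[Theorem B]{Pet}.
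\end{enumerate}
\end{corA}

The references prove these properties for all colourable HHGs. The first property implies exactness, which was obtained in hyperbolic type by Horbez--Huang \cite{HH} and in almost large type by Blufstein--Chepoi--Gui--Osajda \cite{BCGO}.

We do not answer the Question in higher dimensions. Our use of the Gauss--Bonnet formula is specific to dimension two.

\subsection*{A curve graph in dimension two}
In \cite{HMS}, the role of Dehn twists is played by the conjugates of the standard generators and by the centres of dihedral parabolic subgroups. Euclidean triangles require a third family, the \emph{exotic twists} of Section~\ref{sec:flat}. The model is the element $(abc)^2$ of the $(3,3,3)$ group, whose centraliser was studied by Vaskou \cite{Vas}. Let $Y_\Gamma$ be the graph whose vertices are the twists of all three kinds, and whose edges are the commuting pairs listed in Definition~\ref{domains}. It extends the commutation graph of \cite{HMS}.

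\begin{corA}\label{curve}
If $A_\Gamma$ is two-dimensional and $\Gamma$ is connected, then $Y_\Gamma$ is connected and hyperbolic, and $A_\Gamma$ acts on it acylindrically.
\end{corA}

\subsection*{Strategy of proof}
The argument of \cite{HMS} relies on a CAT($-1$) cone-off of the Deligne complex \cite{MP1}, which exists only in hyperbolic type. We work in the CAT(0) Deligne complex itself.

\smallskip\noindent\emph{Step 1:} Describe the flat pieces of the complex. Their walls are co-oriented, as in the study of quasiflats by Huang--Osajda \cite{HO} and of periodic flats by Martin--Przytycki \cite{MP2}. We need to control finite pieces, and do so by a discrete Poincar\'e--Hopf count.

\smallskip\noindent\emph{Step 2:} Attach a quasiline to each twist by means of a quasimorphism on its stabiliser. This idea is taken from \cite{HMS,HRSS}.

\smallskip\noindent\emph{Step 3:} Bound closest-point projections, and prove hyperbolicity of a cone-off. Geodesic triangles and quadrilaterals bound discs that are flat away from boundedly many points, so both tasks reduce to Step 1.

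\smallskip\noindent\emph{Step 4:} Glue the structures of the product regions. Our criterion is in the spirit of \cite{BHMS} and of Mangioni's blowup materials \cite{Man}. Unlike the latter, it allows products of two non-abelian free groups.

\subsection*{Outline of the paper}
Section~\ref{sec:criterion} proves the criterion and Section~\ref{sec:background} collects background. Section~\ref{sec:flat} studies flat pieces and constructs the exotic twists. Section~\ref{sec:domains} defines the domains. Section~\ref{sec:proj} defines the projections, checks the criterion and proves the results above.

\section{A gluing criterion for hierarchical hyperbolicity}\label{sec:criterion}

Throughout, ``bounded'', ``close'' and ``coarsely'' refer to constants that do not depend on the points or domains involved. Coarse maps may take bounded sets as values.

We use the definition of a hierarchically hyperbolic space (HHS) from \cite[Definition 1.1, Proposition 1.11]{BHS2}. It involves a set $\fS$ of domains, with relations of nesting $\nest$ and orthogonality $\perp$. We write $\pnest$ for proper nesting, and $\pitchfork$ when neither relation holds. Each domain has a hyperbolic space $\C U$ and a coarsely Lipschitz, coarsely surjective projection $\pi_U$. There is a bounded set $\rho^V_U\subset\C U$ whenever $V\pnest U$ or $V\pitchfork U$. Distances between projections to $\C U$ are written $d_U$. The geometric axioms are as follows.
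\begin{itemize}
\item \emph{Consistency.} If $U\pitchfork V$, then $\min\{d_U(x,\rho^V_U),d_V(x,\rho^U_V)\}$ is bounded. If $U\nest V$, then $\rho^U_W$ and $\rho^V_W$ are close when both are defined.
\item \emph{Bounded geodesic image} (BGI). If $U\pnest W$ and $d_U(x,y)$ is large, then geodesics from $\pi_W(x)$ to $\pi_W(y)$ pass close to $\rho^U_W$.
\item \emph{Large links.} The domains $U\pnest W$ with $d_U(x,y)$ large are nested in a collection of proper subdomains of $W$ whose size is linearly bounded in $d_W(x,y)$.
\item \emph{Partial realisation.} Any coordinates in pairwise orthogonal domains $V_i$ are coarsely realised by a point that projects close to all the sets $\rho^{V_i}_W$.
\item \emph{Uniqueness.} A bound on $\sup_U d_U(x,y)$ gives a bound on $d(x,y)$.
\end{itemize}
A group is an HHG if a Cayley graph has an equivariant HHS structure with finitely many orbits of domains. It is \emph{colourable} if it preserves a finite partition of $\fS$ into families of pairwise transverse domains.

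We need the realisation theorem \cite[Theorem 3.1]{BHS2} in the following form. A tuple $(b_U)$ is close to the tuple of projections of a point if it satisfies the consistency inequality for transverse pairs and if, for each $U\pnest U'$, either $b_{U'}$ is close to $\rho^U_{U'}$ or some point projects close to both $b_U$ and $b_{U'}$.

\begin{defn}\label{index}
Let $\fS$ be a poset of finite height with greatest element $S$, and let $\perp$ be a symmetric irreflexive relation on it. Put $\fS_V=\{U:U\nest V\}$. We call $\fS$ an \textbf{index set of rank at most two} if:
\begin{itemize}
\item for each $V$, the set $\{U:U\perp V\}$ is empty or equals $\fS_{V^\perp}$ for some $V^\perp\ne S$;
\item no $\fS_V$ with $V\neq S$ contains an orthogonal pair.
\end{itemize}
The elements of $\fA_V=\fS_V\cup\fS_{V^\perp}$ are \textbf{active} for $V$. If $V^\perp$ does not exist, terms involving it are omitted, here and below.
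\end{defn}

The combinatorial axioms of an HHS follow at once, with $V^\perp$ serving as the container for $V$.

Let $\X$ be a connected graph. For each $V\ne S$, suppose given a non-empty set of vertices $P_V$ with $P_V\subset P_{V^\perp}$, a uniformly hyperbolic geodesic space $\C V$, and a coarsely Lipschitz map $\pi_V:\X\to\C V$. Let $\C S$ be the \textbf{cone-off} of $\X$, obtained by joining any two vertices that lie in a common $P_V$, and let $\pi_S$ be the inclusion. For $U\notin\fA_V$ put $\rho^V_U=\pi_U(P_V)$.

\begin{thm}\label{criterion}
These data make $\X$ an HHS if the following hold with uniform constants.
\begin{enumerate}[(I)]
\item The graph $\C S$ is hyperbolic, and BGI holds for the pairs $U\pnest S$.
\item The sets $\rho^V_U$ are bounded.
\item For $V\ne S$ there is an HHS $(F_V,\fS_V)$, with the given hyperbolic spaces and sets $\rho$, and a map $f_V:P_V\to F_V$ that coarsely commutes with the projections to $\C U$, $U\nest V$. The distance between two points of $P_V$ is bounded in terms of the distance between their images in $F_V\times F_{V^\perp}$.
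\item If $\{W,W'\}=\{V,V^\perp\}$ and $U\nest W$, then $f_U\times f_{W'}:P_U\cap P_V\to F_U\times F_{W'}$ is coarsely surjective.
\end{enumerate}
\end{thm}

\begin{proof}
Pairwise orthogonal families have at most two elements, so (IV) gives partial realisation and coarse surjectivity of the projections. It also shows that $P_U$ meets $P_V$ when $U\in\fA_V$, which gives the second part of consistency. We use the following observation repeatedly.

\smallskip
$(*)$ \emph{Let $U\neq S$. Suppose that each edge of a geodesic of $\C S$ is an edge of $\X$, or lies in some $P_V$ with $U\notin\fA_V$. Then the geodesic has bounded image under $\pi_U$.}
\smallskip

Indeed, (I) applies before and after the bounded stretch that is close to $P_U$. On that stretch, each edge has bounded image by (II) and the Lipschitz property.

\smallskip\noindent\textbf{Large links for $S$.} For each edge of a geodesic from $x$ to $y$ that is not in $\X$, choose a $P_V$ containing it. By $(*)$, the domains $V$ and $V^\perp$ so obtained form the required collection.

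\smallskip\noindent\textbf{Consistency.} Let $U\pitchfork U'$. On a geodesic from $x$ to $P_U$, let $x'$ be the first vertex lying in some $P_V$ for which $U$ or $U'$ is active. By $(*)$ we may replace $x$ by $x'$. If both are active, then they are nested in the same one of $V,V^\perp$, and we apply (III). If only $U$ is active, say, then $\pi_{U'}(x')$ lies in $\rho^V_{U'}$, which meets $\rho^U_{U'}$.

\smallskip\noindent\textbf{Gates.} Let $x\in\X$ and $W\ne S$. We claim that some $\mathfrak g_W(x)\in F_W$ has coarsely the same projections as $x$ to all $\C U$ with $U\nest W$. BGI and large links for $W$ then follow from the same axioms in $F_W$.

By realisation in $F_W$, it suffices to consider $U\pnest U'\nest W$ with $\pi_{U'}(x)$ far from $\rho^U_{U'}$, and to find a point of $P_W$ with coarsely the same two coordinates as $x$. Choose $x'\in P_V$ as in the previous paragraph. Then $U$ is active for $V$. So is $U'$, since otherwise $\pi_{U'}(x')$ would be close to $\rho^U_{U'}$. By (IV), there are $y_1\in P_V\cap P_{U'}$ and $y_2\in P_{U'}\cap P_W$ that project close to $\pi_{U'}(x')$. BGI in the spaces of (III) bounds $d_U(x',y_1)$ and $d_U(y_1,y_2)$. So $y_2$ is as required.

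\smallskip\noindent\textbf{Uniqueness.} Suppose that $\sup_Ud_U(x^n,y^n)$ is bounded while $d(x^n,y^n)\to\infty$. Fix a non-principal ultrafilter. For the rest of the proof, points and domains are sequences, identified when they agree almost everywhere. A quantity is \emph{finite} if its ultralimit is.

Since $d_S(x,y)$ is finite, there is a path $x=x_0,\dots,x_k=y$ in $\C S$. Let $\mathcal U$ be the set of domains $U$ for which some $d_U(x_{i-1},x_i)$ is infinite. Apply large links repeatedly, starting from $S\notin\mathcal U$ and stopping at members of $\mathcal U$. This shows that $\mathcal U$ has finitely many maximal elements. Choose the path to minimise first the largest height of a member of $\mathcal U$, and then the number of members of that height.

Suppose that $\mathcal U\neq\emptyset$, and take $U\in\mathcal U$ of largest height. Let $i$ and $j$ be the first and last indices $l$ for which $d_U(x_{l-1},x_l)$ is infinite. Then $x_{i-1}$ and $x_i$ lie in some $P_V$ with $U\nest W$, where $\{W,W'\}=\{V,V^\perp\}$. By (IV), choose $p\in P_U\cap P_V$ mapping close to $(\mathfrak g_U(x_{i-1}),f_{W'}(x_{i-1}))$.

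If $U'\nest U$, or $U'\nest W'$, or $U'\notin\fA_V$, then $d_{U'}(x_{i-1},p)$ is finite. For any other $U'$ we have $\pi_{U'}(p)\subset\rho^U_{U'}$. By consistency or BGI, this set is close to a geodesic from $\pi_{U'}(x_{i-1})$ to $\pi_{U'}(x_i)$. Hence $d_{U'}(x_{i-1},p)$ can be infinite only for $U'\in\mathcal U-\{U\}$.

Choose $q\in P_U$ in the same way for $x_j$, and consider the path
\[x_0,\dots,x_{i-1},p,q,x_j,\dots,x_k.\]
By the triangle inequality, $d_{U'}(p,q)$ is finite for $U'\notin\mathcal U$. It is also finite for $U'=U$, since $d_U(x,p)$, $d_U(q,y)$ and $d_U(x,y)$ are finite. This contradicts minimality.

So $\mathcal U=\emptyset$, and each $\sup_Ud_U(x_{i-1},x_i)$ is finite. By (III), each $d(x_{i-1},x_i)$ is finite, a contradiction.
\end{proof}

\section{Background on Artin groups and Deligne complexes}\label{sec:background}

\subsection{The Deligne complex}
Let $\Gamma$ be a finite simplicial graph with edge labels $m_{ss'}\ge2$. The Artin group $A=A_\Gamma$ is generated by the vertices of $\Gamma$, with a relation $ss's\cdots=s'ss'\cdots$ between words of length $m_{ss'}$ for each edge. From now on $A$ is two-dimensional. A set $Z$ of vertices generates the Artin group $A_Z$ of the full subgraph on $Z$, and $A_Z\cap A_{Z'}=A_{Z\cap Z'}$ \cite{vdL}.

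The \textbf{Deligne complex} $D$ has three kinds of vertices: the elements $g\in A$, called \textbf{centres}; the cosets $g\langle s\rangle$; and the cosets $gA_{\{s,s'\}}$ for edges $ss'$, called \textbf{dihedral vertices} of label $m_{ss'}$. A \textbf{spoke}, of length $1$, joins $g$ to $g\langle s\rangle$. A \textbf{mirror edge} joins $g\langle s\rangle$ to $gA_{\{s,s'\}}$. The \textbf{cells} are the Euclidean quadrilaterals $g,g\langle s\rangle,gA_{\{s,s'\}},g\langle s'\rangle$, with angles $\pi-\pi/m_{ss'}$, $\pi/2$, $\pi/m_{ss'}$, $\pi/2$. This metric is CAT(0) \cite{CD}. Centres, and interior points of spokes and cells, have trivial stabilisers. Fix $\varepsilon>0$ such that $\pi/2$ and all angles of cells are multiples of $2\varepsilon$.

The link of a centre is $\Gamma$, with edges of length $\pi-\pi/m_{ss'}\in[\pi/2,\pi)$. Its cycles of length $2\pi$ are the squares with all labels $2$ and the \textbf{Euclidean triangles} $(3,3,3)$, $(2,4,4)$, $(2,3,6)$. The link of $g\langle s\rangle$ is complete bipartite, so a geodesic edge path consists only of spokes or only of mirror edges.

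These descriptions show that the Deligne complex $D_Z$ of $A_Z$ is locally convex, and hence convex, in $D$. If translates of $D_Z$ and $D_{Z'}$ meet, then they share a centre $g$, and their intersection is $gD_{Z\cap Z'}$.

\subsection{Standard trees and dihedral links}
A \textbf{standard twist} is a conjugate $a$ of a generator. Its fixed-point set $T_a$ is a \textbf{standard tree}. The next facts are in \cite[Sections 2 and 4]{MP1} and \cite[Section 2.2]{HMS}; they do not require hyperbolic type.

\begin{lemma}\label{known}
\begin{enumerate}
\item The set $T_a$ is a convex tree whose edges are mirror edges with stabiliser $\langle a\rangle$. Each mirror edge and each vertex $g\langle s\rangle$ lies in exactly one standard tree.
\item The stabiliser $G_a$ of $T_a$ is the centraliser of $a$. The group $G_a/\langle a\rangle$ is free of finite rank, and acts cocompactly on $T_a$.
\item Let $v$ have label at least $3$. Its stabiliser $G_v$ has infinite cyclic centre $\langle z_v\rangle$, with virtually free quotient. If $v\in T_a$ and $k\neq0$, then the centraliser of $a^k$ in $G_v$ is $\langle a,z_v\rangle\cong\Z^2$. Distinct standard twists fixing $v$ do not commute.
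\end{enumerate}
\end{lemma}

The edges of the link of a dihedral vertex correspond to the elements of the coset. A path in this link \emph{reads} $s^k$ when it passes from the edge $g$ to the edge $gs^k$.

\begin{lemma}[{\cite[Lemma 39]{Cri}, \cite[Section 3]{MP2}}]\label{crisp}
Let $m_{ss'}\ge3$, let $w=s'ss'\cdots$ have $m_{ss'}-1$ letters, and let $s''\in\{s,s'\}$ satisfy $sw=ws''$. Up to cyclic permutation, inversion and exchange of $s$ and $s'$, every cycle of length $2\pi$ in the link of $A_{\{s,s'\}}$ reads $s^kw(s'')^{-k}w^{-1}$ with $k\ne0$.
\end{lemma}

\begin{cor}\label{straight}
Consider two mirror edges at distance $\pi$ in the link of a dihedral vertex.
\begin{enumerate}
\item If the label is $2$, or if three paths of length $\pi$ join them, then they lie in one standard tree.
\item If the label is at least $3$ and both lie in $T_a$, then the exponents read by a path of length $\pi$ between them are all $1$ or all $-1$.
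\end{enumerate}
\end{cor}

\begin{proof}
Label $2$ is clear. Of three paths, two begin with edges $g$ and $gs^k$ with $|k|\ge2$. Lemma~\ref{crisp}, applied to their union, shows that the two mirror edges have the same stabiliser. For (2), apply the lemma to the union of the path and its image under $a^2$.
\end{proof}

\subsection{Diagrams}
A piecewise geodesic loop in $D$ is an edge loop in some triangulation, so it bounds a reduced van Kampen diagram $\Delta$. We give $\Delta$ the induced piecewise Euclidean metric. Its links immerse into those of $D$. So its angles are at least $2\pi$ at interior points, and at least $\pi$ at interior points of geodesic sides. In particular, $\Delta$ is CAT(0). The amount by which an angle surpasses its lower bound is its \textbf{excess}.

A positive excess is at least $\varepsilon$ at an interior point of $\Delta$. The same holds along a side that lies in the $1$-skeleton, or that meets all edges at angles in $\varepsilon\Z$.

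Let $R$ be a convex subcomplex, and write $\bar x$ for the point of $R$ closest to $x$.

\begin{lemma}\label{diagram}
Suppose that $[x,y]$ misses $R$, and that $[x,\bar x]$ and $[y,\bar y]$ do not meet outside $R$. Delete their overlaps with $[x,y]$. Then there is a reduced diagram $\Delta$, homeomorphic to a disc, bounded by these two \emph{sides}, the \emph{top} $[x,y]$, and a \emph{base} $\beta$ in the $1$-skeleton of $R$. No cell along $\beta$ lies in $R$.

If $\beta$ is a point, the angle there is less than $\pi$. Otherwise the angles are at least $\pi/2$ at the ends of $\beta$ and at least $\pi$ along it, and the total excess of $\Delta$ away from $x$ and $y$ is less than $\pi$.
\end{lemma}

\begin{proof}
The sides and top form a path that is embedded outside $R$ and meets $R$ only at its ends. Choose a path $\beta\subset R$ closing it up, and a diagram, minimising first the area and then the length of $\beta$. The sides and top lie in one disc component, which by minimality is the whole diagram. If a triangle along $\beta$ were in $R$, we could push $\beta$ across it. So there is none, and $\beta$ lies in the original $1$-skeleton.

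An immersed path in a link that leaves the link of $R$ and returns to it has length at least $\pi$, by convexity. This gives the bound along $\beta$. The bound at its ends holds because $\bar x$ and $\bar y$ are closest points. The angles at $x$ and $y$ are positive, so the remaining claims follow from the Gauss--Bonnet formula.
\end{proof}

A \textbf{collar} of a geodesic segment in the $1$-skeleton is a thin, locally isometrically immersed rectangle having the segment as one side. A segment of $R$ is \textbf{exposed} if it has a collar whose cells along the segment are outside $R$. Cutting $\beta$ at its points of positive excess gives the following.

\begin{cor}\label{exposed}
If $[x,y]$ misses $R$, then $\bar x$ and $\bar y$ are joined by at most $\pi/\varepsilon+1$ exposed segments.\qed
\end{cor}

\section{Flat patches and exotic twists}\label{sec:flat}

\subsection{Walls}
A \textbf{flat patch} is a convex planar set with a local isometry to $D$. The cells around a centre in its interior form a \textbf{chamber}, which is a square or a triangle according to the corresponding cycle of $\Gamma$. The cycles of adjacent chambers share two consecutive edges. So, away from a bounded neighbourhood of its boundary, a patch is either tiled by squares, or lies in a single $gD_Z$ with $Z$ a Euclidean triangle. The lines of mirror edges are its \textbf{walls}. In the square case, each wall lies in a standard tree.

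Fix a Euclidean triangle $Z$ with largest label $m\in\{3,4,6\}$. A patch in $D_Z$ is part of the corresponding Coxeter tiling, which has $m$ families of parallel walls. Vertices of label $m$ are called \textbf{special}. They occur periodically on every wall, and they lie on walls of all $m$ families. Two walls at angle $\pi/m$ meet at a special vertex.

Co-orient the common side of the chambers with centres $g$ and $gs^k$, $k>0$, from the first to the second. Call it \textbf{light} if $k=1$, and \textbf{heavy} otherwise. It is \textbf{co-oriented by} a vector if that vector points to its positive side. Lemma~\ref{crisp} and the commutation relation give the following.

\begin{lemma}\label{coherent}
In a flat patch in $D_Z$, the number $k$ and the co-orientation are constant along each wall. The walls through an interior vertex are all co-oriented by some common vector. This remains true if the co-orientations of heavy walls are changed arbitrarily.\qed
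\end{lemma}

Two parallel walls form a \textbf{source} if they are co-oriented away from each other, and a \textbf{sink} if they are co-oriented towards each other.

\begin{lemma}\label{saddle}
However the heavy walls are co-oriented, a source and a sink do not bound a parallelogram in the interior of a flat patch.
\end{lemma}

\begin{proof}
Suppose they do. If the parallelogram has $p$ interior vertices, and $q$ boundary vertices other than its corners, then it contains $2p+q+2$ chambers. Call a corner of a chamber \emph{pure} if its two sides both point in or both point out. Every chamber has a pure corner.

If $\xi$ co-orients the walls through a vertex, the pure corners there are the two that contain $\pm\xi$. So the parallelogram has two pure corners at each of the $p$ vertices, one at each of the $q$ vertices, and none at its own four corners. Thus $2p+q\ge2p+q+2$, which is absurd.
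\end{proof}

\subsection{Exotic regions}
A \textbf{marked chamber} is a chamber $c$ of $D_Z$ with a constant direction field $\xi$. Two marked chambers with a common side are \textbf{linked} if their fields agree when they are laid next to each other in the plane, and if moreover the common side is either parallel to the field, or light and co-oriented by it. A gallery of chambers is \textbf{admissible for $\xi$} if carrying $\xi$ along it gives a sequence of linked chambers.

Let $E(c,\xi)$ consist of the marked chambers reached from $(c,\xi)$ in this way, with linked chambers glued along their common sides. Call $\xi$ a \textbf{wall direction} if it is parallel to a wall of the Coxeter tiling.

\begin{prop}\label{exotic}
The complex $E=E(c,\xi)$ embeds isometrically in $D$, and its links have diameter $\pi$. If $\xi$ is not a wall direction, then $E$ is a plane. If it is, then:
\begin{enumerate}
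\item $E=\R\times\T$, where $\T$ is a simplicial tree and the field points along $\R$.
\item The wall over a vertex of $\T$ lies in a standard tree $T_a$. The group $\langle a\rangle$ preserves $E$ and its field, and permutes the strips along this wall simply transitively.
\item The stabiliser $G_E$ of $E$ and its field has a central element $\tau$ that translates along $\R$ and acts trivially on $\T$. The group $G_E/\langle\tau\rangle$ is virtually free of finite rank, and acts cocompactly on $\T$ with finite edge stabilisers.
\end{enumerate}
\end{prop}

\begin{proof}
Consider a dihedral vertex of $E$, of label $n$. If no wall through it is parallel to the field, then going around it we read $n$ positive letters followed by $n$ negative ones. This is the Artin relation, so the link is a circle of length $2\pi$.

Otherwise, start at a chamber whose side of type $s$ is parallel to the field. The other parallel side is reached by an alternating word $w$ of length $n-1$, with all exponents $1$ or all $-1$. The relations $s^kw=w(s'')^k$ show that the link is the suspension of $\Z$, and that its two poles have the same stabiliser.

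The remaining links are also circles of length $2\pi$ or suspensions. All the links immerse in links of $D$, which have girth at least $2\pi$, so they embed isometrically. Hence $E\to D$ is a local isometry, and so an isometric embedding \cite[II.4.14]{BH}. If $\xi$ is not a wall direction, all links are circles and $E$ is a plane.

The field generates an isometric flow along geodesics, so (1) follows from \cite[II.2.14]{BH}. The description of the links gives (2).

Only finitely many markings occur up to translation, so $G_E$ acts freely and cofinitely on the chambers of $E$. The elements preserving a strip and each of its walls therefore form an infinite cyclic group of translations. Let $\tau$ be the generator that moves in the direction of the field. By Lemma~\ref{known}, it commutes with the standard twists of both walls. So it preserves the neighbouring strips, and by induction all strips. Such a translation commutes with every isometry preserving the field. Finally, $G_E/\langle\tau\rangle$ acts cocompactly on $\T$ with finite edge stabilisers and virtually cyclic vertex stabilisers, so it is virtually free.
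\end{proof}

For a wall direction $\xi$, we call $E$ with its field an \textbf{exotic region}, and $\tau$ its \textbf{exotic twist}. The same terms apply to their $A$-translates. The regions $E=E(c,\xi)$ and $E'=E(c,\xi')$ are \textbf{adjacent} if the wall directions $\xi,\xi'$ make an angle $\pi/m$.

\begin{lemma}\label{adjacent}
The common chambers of adjacent regions $E,E'$ form a plane $\R\times\ell\subset E$, and the line $\ell\subset\T$ determines $E'$. The two twists generate $\Z^2$ and preserve both regions, and $\tau'$ translates $\ell$.
\end{lemma}

\begin{proof}
By convexity, two common chambers are joined by a common gallery. A gallery is admissible for both $\xi$ and $\xi'$ exactly when it is admissible for their bisector. So the common chambers form a plane, which is a union of flow lines. Its walls parallel to $\xi$ are co-oriented by $\xi'$, and this determines $\xi'$. The twists translate this plane along $\xi$ and $\xi'$, and $A$ acts freely on chambers. The remaining claims follow.
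\end{proof}

\subsection{Periodic segments and flat discs}
Let $J$ be a segment of a standard tree with a collar in $D_Z$. We call $J$ \textbf{periodic} if the gallery of chambers met by the collar is admissible for one of the two directions of $J$. In that case the gallery lies in a single strip of an exotic region, and $J$ lies in a wall of that strip.

By Corollary~\ref{straight}(2), at a special vertex inside $J$ all transverse walls are light and co-oriented by one direction of $J$. We call this direction the \textbf{sign} of the vertex.

\begin{lemma}\label{oblique}
Suppose that $J$ has a special vertex in its interior, and that its gallery is admissible for a wall direction $\xi$. Then $J$ is periodic. If $J$ is not parallel to $\xi$, then the two exotic regions so obtained are adjacent.
\end{lemma}

\begin{proof}
Assume that $J$ is not parallel to $\xi$, and let $\xi'$ be the sign of a special vertex. Every wall through that vertex parallel to neither $\xi$ nor $\xi'$ is co-oriented by both. So no wall direction lies strictly between them, and their angle is $\pi/m$. As $m\geq3$, it follows that all special vertices have the same sign $\xi'$.

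Walls parallel to $\xi$ cross $J$ at special vertices, so they are light and co-oriented by $\xi'$. The other transverse walls are light and co-oriented by $\xi$, and hence also by $\xi'$.
\end{proof}

\begin{lemma}\label{isosceles}
Suppose that $J\subset T_a$ is the base of a flat isosceles triangle in $D_Z$ with base angles $\pi/m$. Then, outside three intervals of bounded length, $J$ consists of at most two periodic segments.
\end{lemma}

\begin{proof}
The triangle and its image under $a$ form a flat rhombus. Suppose that special vertices $v_1<v_2<v_3$ inside $J$ have alternating signs. Take the walls rising to the right at angle $\pi/m$ through $v_1$ and $v_2$, and those rising to the left through $v_2$ and $v_3$. One pair is a source and the other is a sink, contradicting Lemma~\ref{saddle}. So the sign changes at most once.

Consider a stretch of constant sign $\xi$, and a wall $H$ crossing it far from its ends. Choose a special vertex $v\in H$ close to $J$. The two walls through $v$ at angle $\pi/m$ to $J$ meet the stretch at special vertices, so they are co-oriented by $\xi$. Any vector co-orienting both makes an angle less than $\pi/m$ with $\xi$. By Lemma~\ref{coherent}, $H$ is co-oriented by $\xi$. It is light, since otherwise we could have reversed it.
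\end{proof}

\begin{prop}\label{discs}
Any two points of a round flat disc in $D$ are joined by boundedly many steps, each of which has length at most $1$ or stays in one standard tree or exotic region.
\end{prop}

\begin{proof}
It suffices to consider a concentric disc $B$ whose radius $r$ is smaller by a large constant. In the square case, each point of $B$ is close to a vertical wall, and this wall crosses a horizontal wall passing close to the centre. So assume that the chambers are triangles.

Order each family of parallel walls, and successively co-orient each heavy wall oppositely to its predecessor. A \emph{switch} is a pair of consecutive parallel walls with opposite co-orientations. Within a family, switches are alternately sources and sinks. Choose $r_1$ so that each point of a wall is within $r_1$ of a special vertex of that wall. A segment \emph{sees} a switch if it comes within $r_1$ of one of its two walls.

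\smallskip\noindent\textbf{Claim 1.} \emph{A segment $J\subset B$ that avoids vertices and sees switches in at most one family $\mathcal F$ lies in an exotic region.}

In each other family, the walls within $r_1$ of $J$ are light and have a common co-orientation. Suppose that the same holds for the walls of $\mathcal F$ that meet $J$. Apply Lemma~\ref{coherent} at a special vertex within $r_1$ of $J$, chosen on such a wall if there is one. We obtain a vector for which the gallery of $J$ is admissible. The gallery is then also admissible for a nearest wall direction.

Otherwise, apply Lemma~\ref{coherent} at special vertices on two oppositely co-oriented walls of $\mathcal F$, or twice on a heavy one. We obtain two vectors that co-orient all the other families and point to opposite sides of $\mathcal F$. A convex combination of them is parallel to $\mathcal F$, and the gallery is admissible for it. This proves the claim.

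\smallskip
Let $I$ be a quarter of a radius of $B$. After a small perturbation, $I$ avoids vertices.

\smallskip\noindent\textbf{Claim 2.} \emph{Given two families $\mathcal F,\mathcal F'$, one of the two triangles with base $I$ and other sides parallel to $\mathcal F,\mathcal F'$ lies in $B$.}

Centre $B$ at the origin, and write $I=[-tu,-tu+ru/4]$ with $|u|=1$ and $0\le t\le r$. Decompose $u=w+w'$ along the two families. Their angle is at least $\pi/6$, so $|w|,|w'|\le2$. We may assume that $\langle w,u\rangle\ge1/2$. Then
\[|-tu+rw/4|^2\le t^2-tr/4+r^2/4\le r^2.\]

\smallskip\noindent\textbf{Claim 3.} \emph{For a large constant $r_2$, there are no five $r_2$-separated intervals $J_1<\dots<J_5$ of $I$ that all see switches in both $\mathcal F$ and $\mathcal F'$.}

We may assume that $\mathcal F'$ makes an angle at least $\pi/12$ with $I$. Then different intervals see different switches of $\mathcal F'$. So both a source and a sink of $\mathcal F'$ pass close to points of $I$ before $J_3$, and the same is true after $J_3$. By Claim 2, a switch of $\mathcal F$ seen by $J_3$ crosses either both of the former or both of the latter, within a bounded distance of $B$. This contradicts Lemma~\ref{saddle}.

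\smallskip
By Claim 3, there is a bound on the number of $r_2$-separated intervals of $I$ that each see two families. Cutting greedily, we cover $I$ by boundedly many intervals that either have bounded length or satisfy Claim 1.
\end{proof}

\section{The domains and their hyperbolic spaces}\label{sec:domains}

\subsection{The index set}
A \textbf{twist} $t$ is an element of one of the following three kinds. It comes with a \textbf{region} $R_t\subset D$ and a set $P_t\subset A$.
\begin{itemize}
\item A standard twist $a$. Here $R_a=T_a$, and $P_a$ is the set of $g$ such that $g^{-1}ag$ is a generator.
\item An element $z_v$, where $v$ has label at least $3$. Here $R_{z_v}=\{v\}$, and $P_{z_v}$ is the coset $v$.
\item An exotic twist $\tau$, regarded as remembering its exotic region $R_\tau$. Here $P_\tau$ is the set of centres in $R_\tau$.
\end{itemize}

For a non-empty set $X$ of generators, let $X^\perp$ be the set of generators joined to every element of $X$ by an edge labelled $2$. Suppose that $X^\perp\ne\emptyset$. By two-dimensionality, neither set spans an edge, so $D_{X\cup X^\perp}=D_X\times D_{X^\perp}$ is a product of trees.

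If $X=\{s\}$, let $[g,X]$ denote the twist $gsg^{-1}$. If $|X|\ge2$, let $[g,X]$ be the pair $(gA_{X\cup X^\perp},X)$. We call this a \textbf{free domain}, and put $P_{[g,X]}=gA_{X\cup X^\perp}$ and $R_{[g,X]}=gD_{X\cup X^\perp}$. Such a region is called a \textbf{product}.

\begin{defn}\label{domains}
The set $\fS$ consists of a symbol $S$, the twists, the free domains, and a symbol $t^\perp$ for each twist $t$. We put $R_{t^\perp}=R_t$ and $P_{t^\perp}=P_t$. The orthogonal pairs are:
\begin{itemize}
\item $[g,X]\perp[g,X']$ if $X'\subset X^\perp$;
\item $a\perp z_v$ if $v\in T_a$;
\item $a\perp\tau$ if $T_a$ contains a wall of $R_\tau$ parallel to the field;
\item $\tau\perp\tau'$ if their regions are adjacent;
\item $t\perp t^\perp$.
\end{itemize}
The nesting relations, besides $U\nest U\nest S$, are $[g,X]\nest[g,X']$ if $X\subset X'$, and $U\nest t^\perp$ if $U\perp t$.
\end{defn}

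Let $G_U$ be the stabiliser of $U$. Put $H_t=\langle t\rangle$ for a twist, and $H_{[g,X]}=gA_Xg^{-1}$. These groups are normal in the corresponding stabilisers. For each twist, $Q_t=G_t/\langle t\rangle$ is virtually free of finite rank.

The sets $P_U$ and $P_V$ meet whenever $U$ and $V$ are nested or orthogonal. Each element of $A$ lies in $P_U$ for only finitely many $U$. Hence there are finitely many orbits of domains, and of pairs with $P_U\cap P_V\ne\emptyset$, and $G_U\cap G_V$ acts cofinitely on $P_U\cap P_V$. All choices below are made on orbit representatives and then translated, so the resulting constants are uniform.

The \textbf{peripheral domains} of a twist $t$ are the twists orthogonal to it, except that for standard $t$ we replace the standard ones by the domains $[g,\{s\}^\perp]$ with $gsg^{-1}=t$. Every $U\pnest t^\perp$ is nested in a peripheral domain.

\begin{lemma}\label{peripheral}
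For each peripheral domain $U$ of $t$, the group $H_U$ lies in $G_t$ and embeds in $Q_t$ with finite index in the stabiliser of $U$. The stabilisers in $Q_t$ of distinct peripheral domains have finite intersection.
\end{lemma}

\begin{proof}
An infinite finitely generated subgroup of a virtually free group has finite index in its normaliser. So the assertion on the index follows from the embedding. For $t=z_v$, everything follows from Lemma~\ref{known}(3).

In the other cases, $Q_t$ acts on a tree with finite edge stabilisers, and we associate a subtree with each peripheral domain. For $t=\tau$, Proposition~\ref{exotic} and Lemma~\ref{adjacent} give distinct vertices and lines of $\T$. For $t=a$, the subtrees of $T_a$ are:
\begin{itemize}
\item the vertex $v$, for $z_v$;
\item the tree $g(D_{\{s\}^\perp}\times\{\langle s\rangle\})$, for $[g,\{s\}^\perp]$; this is a maximal subtree in which all dihedral vertices have label $2$;
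\item the wall $R_\tau\cap T_a$, for $\tau$; this line contains special vertices, and it determines $\tau$, since the field is given by their sign.
\end{itemize}
In each case $H_U$ acts faithfully on the tree, so it embeds in $Q_t$.

Now compare two subtrees. If neither comes from an exotic twist, they are disjoint, and their common stabiliser fixes an edge. If one is a line coming from an exotic twist, an infinite common stabiliser would contain a translation of that line. The other subtree would then contain the line, which the descriptions exclude.
\end{proof}

\begin{lemma}\label{ranktwo}
The set $\fS$ is an index set of rank at most two. We have $(t^\perp)^\perp=t$, and $[g,X]^\perp=[g,X^\perp]$ for $|X|\geq2$. Moreover $P_V\subset P_{V^\perp}$.
\end{lemma}

\begin{proof}
Two representatives of a free domain $[g,X]$ have the form $g$ and $guu'$, with $u\in A_X$ and $u'\in A_{X^\perp}$. Right multiplication by $u'$ does not change $[g,X']$ if $X'\subset X$. Right multiplication by $u$ does not change it if $X'\supset X$ or $X'\subset X^\perp$. So relations passing through a free domain can be written with one representative. This gives transitivity of nesting and the formula for $[g,X]^\perp$.

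The only other point to check is that no $\fS_V$ with $V\neq S$ contains an orthogonal pair. If one did, there would be three pairwise orthogonal twists $t,u,u'$. As $\langle u,u'\rangle\cong\Z^2$ and the groups $H_U$ are free, $u$ and $u'$ are nested in distinct peripheral domains $U,U'$ of $t$. Now $u$ stabilises both $U$ and $u'U$, so $u'U=U$ by Lemma~\ref{peripheral}. Then $u'$ stabilises both $U$ and $U'$, contradicting that lemma.
\end{proof}

\subsection{Quasilines and quasitrees}
The next lemma follows the construction in \cite[Section 4.1]{HMS}.

\begin{lemma}\label{qm}
For each twist $t$, there is a homogeneous quasimorphism $\phi_t:G_t\to\R$ with $\phi_t(t)\ne0$ that vanishes on $H_U$ for all $U\pnest t^\perp$.
\end{lemma}

\begin{proof}
There is a homomorphism $\lambda:G_t\to\R$ with $\lambda(t)\ne0$. We take the translation along $\R$ if $t$ is exotic, and the exponent sum otherwise.

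Let $U$ be peripheral. There is a homomorphism $G_t\cap G_U\to\R$ that kills $t$ and agrees with $\lambda$ on $H_U$. Indeed, if $U$ is free then $G_t\cap G_U=\langle t\rangle\times H_U$. If $U$ is a twist, this product is central and of finite index, and we use the transfer.

By Lemma~\ref{peripheral}, the stabilisers in $Q_t$ of orbit representatives of peripheral domains form a finite almost malnormal family of quasiconvex subgroups. Such a family is hyperbolically embedded (\cite[Theorem 7.11]{Bow1}, \cite[Proposition 4.28]{DGO}). So homomorphisms from its members to $\R$ extend simultaneously, up to bounded error, to a quasimorphism of $Q_t$ \cite[Theorem 4.2]{HuO}. Homogenise this extension, pull it back to $G_t$, and subtract it from $\lambda$. The result vanishes on all the groups $H_U$, by conjugation invariance.
\end{proof}

For a twist $t$, let $F_t=\C t$ be the Cayley graph of $G_t$ for the generating set $\{g:|\phi_t(g)|<C\}$, with $C$ large. Then $\phi_t:\C t\to\R$ is a quasi-isometry \cite[Lemma 4.15]{ABO}. An element on which $\phi_t$ vanishes moves each vertex by at most $1$. Choose a $G_t$-equivariant map $f_t:P_t\to F_t$.

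Now let $W$ be free or of the form $t^\perp$. The virtually free group $G_W/H_{W^\perp}$ acts freely and cofinitely on $H_{W^\perp}\backslash P_W$. Let $F_W$ be an invariant, connected, locally finite graph on this set, and let $f_W:P_W\to F_W$ be the quotient map.

For $U\pnest W$, put $P^W_U=f_W(P_U\cap P_W)$. By the normaliser argument of Lemma~\ref{peripheral}, this is a finite union of $H_U$-orbits, so it is quasiconvex. Let $\C W$ be the cone-off of $F_W$ along these sets. Coning off uniformly quasiconvex subsets of a hyperbolic graph gives a hyperbolic graph, in which the original geodesics are Hausdorff close to geodesics \cite[Section 2]{KR}. So $\C W$ is hyperbolic.

We record two consequences of the construction, valid whenever the groups involved are defined.

\smallskip
$(\dagger)$ \emph{The group $H_U$ acts properly and coboundedly on $F_U$. If $V\perp U$, then $H_V\le G_U$, and its elements move all points of $F_U$ and $\C U$ a bounded distance.}

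\begin{lemma}\label{product}
Condition (IV) and the last sentence of condition (III) of Theorem~\ref{criterion} hold.
\end{lemma}

\begin{proof}
The group $G_V$ acts properly and coboundedly on $F_V\times F_{V^\perp}$. For $V=t$ or $t^\perp$, this holds because $t$ is central and $\phi_t(t)\ne0$. For free $V$, it follows from $(\dagger)$ and $G_V=H_V\times H_{V^\perp}$. This gives the assertion in (III), and also (IV) when $U=W$.

If $U\pnest W$, then $H_U\times H_{W'}$ preserves the non-empty set $P_U\cap P_V$. It acts coboundedly on $F_U\times F_{W'}$ by $(\dagger)$.
\end{proof}

\section{The geometry of the projections}\label{sec:proj}

\subsection{Construction of the projections}
We identify $A$ with the set of centres of $D$. We use the following standard principle. Suppose that a group acts cocompactly on a connected metric complex, and that the vertex stabilisers have bounded orbits in some other isometric action. Sending vertices to such orbits gives an equivariant, coarsely Lipschitz coarse map from the complex to the second space.

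For $U\neq S$, let $\bar x$ be the point of $R_U$ closest to $x$. There are three types of projection.

\smallskip\noindent\textbf{Type 1: $U$ is $a^\perp$, $\tau$, $\tau^\perp$ or free.} The principle gives a map $R_U\to\C U$. Indeed, each vertex stabiliser in $G_U$ is generated by at most two commuting twists, each of which has bounded orbits in $\C U$. Let $\pi_U(x)$ be the image of $\bar x$. This map is coarsely Lipschitz on all of $D$.

\smallskip\noindent\textbf{Type 2: $U$ is $z_v$ or $z_v^\perp$.} The principle applies to the link of $v$ with its path metric. For $x\ne v$, let $\pi_U(x)$ be the image of the direction of $[v,x]$.

\smallskip\noindent\textbf{Type 3: $U$ is a standard twist $a$.} For $g\in P_a$, put $\psi(g)=f_a(g)$. If the centre $g$ of a cell meeting $T_a$ is not in $P_a$, then $g\in P_{z_v}$ for a unique vertex $v\in T_a$. In that case put $\psi(g)=f_a(g')$, where $g'\in P_a\cap P_{z_v}$ has image in $F_{z_v^\perp}$ closest to that of $g$. This is coarsely well defined by $(\dagger)$. We have two boundedness properties.
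\begin{enumerate}[(a)]
\item If $T_b\ne T_a$ meets $T_a$ at a vertex $v$ of label at least $3$, then $\psi(P_b\cap P_{z_v})$ is bounded. Indeed, distinct cosets of an almost malnormal quasiconvex family have bounded projections to each other.
\item If an edge meets $T_a$ but is not contained in it, then the centres of the cells containing it have bounded image under $\psi$. This is trivial for a spoke. At a vertex of label $2$ it follows from $(\dagger)$, and otherwise from (a).
\end{enumerate}
For $x\notin T_a$, the final germ of $[x,\bar x]$ lies in a cell or a spoke, with centre $g$ say. Put $\pi_a(x)=\psi(g)$, which is coarsely well defined by (b). We also note:
\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item Suppose that $x\notin T_a$ lies in a cell with centre $g$, sufficiently near its dihedral vertex $v\in T_a$. Then $\pi_a(x)$ is close to $\psi(g)$.
\end{enumerate}
Indeed, $[x,\bar x)$ traces a path of length at most $\pi/2$ in the link of $v$, which avoids $T_a$. So (b) applies boundedly many times.

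\smallskip
In all three types, $\pi_U$ is constant on $[x,\bar x)$. On $P_U$ it is close to $f_U$, by equivariance and cofiniteness.

\subsection{Segments that miss a region}
A segment in a plane $\R\times\ell$ of an exotic region is \textbf{generic} if it avoids vertices and its angles with the edges are odd multiples of $\varepsilon$. Any two points of such a plane are joined, after a small perturbation, by two generic segments.

A segment is \textbf{short} if its length is at most a fixed constant, chosen larger than $2$ and than the diameters of the cells. A \textbf{test segment} is a geodesic segment that is short, or generic, or contained in a standard tree.

Any two points of a region are joined within it by boundedly many test segments. In a product, we use a horizontal and a vertical standard tree. Each point of $P_V$ is joined to $R_V$ by a short segment that meets standard trees at most at its end.

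\begin{prop}\label{miss}
Every test segment disjoint from $R_U$ has bounded image under $\pi_U$. If $R_U$ is not a standard tree, the same holds for every geodesic disjoint from $R_U$.
\end{prop}

\begin{proof}[Proof when $R_U$ is not a standard tree]
If $R_U=\{v\}$, Lemma~\ref{diagram} bounds the distance in the link by $\pi$. In the other cases, by Corollary~\ref{exposed}, it suffices to bound the image of an exposed segment $J$.

\smallskip\noindent\textbf{Products.} Let $U=[g,X]$. All cells along a mirror edge of $R_U$ lie in $R_U$, so $J$ consists of spokes. At a centre, the collar follows a path of length $\pi$ in $\Gamma$. This path consists of two edges labelled $2$, and its midpoint $s$ is not in $X\cup X^\perp$. The generator $s$ does not change at the other vertices of $J$.

So the projection of $J$ to $D_X$ lies in a translate of $D_{X'}$, where $X'=X\cap\{s\}^\perp\subsetneq X$. This has bounded image in $\C U$.

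\smallskip\noindent\textbf{Exotic regions.} Let $R_U=R_\tau$. Two vertices of a triangle of $\Gamma$ are at distance less than $\pi$, so a geodesic of spokes in $R_\tau$ has length at most $2$. Assume then that $J$ is long and consists of mirror edges. It is not parallel to the field, since all cells along such an edge that lie in a collar of $J$ belong to $R_\tau$.

At each dihedral vertex, the two edges of $J$ are joined by two paths of length $\pi$ in the link of $R_\tau$, and by a third in the collar. By Corollary~\ref{straight}, $J$ lies in a standard tree. Apply Lemma~\ref{oblique} to a collar of $J$ inside $R_\tau$. We find that $J$ is close to a $\langle\tau'\rangle$-orbit in $P_\tau\cap P_{\tau'}$, for some $\tau'\perp\tau$. This orbit is bounded in $\C\tau$ by $(\dagger)$, and it is coned off in $\C\tau^\perp$.
\end{proof}

\begin{proof}[Proof when $R_U=T_a$]
Let $[x,y]$ be a test segment missing $T_a$. If $[x,\bar x]$ and $[y,\bar y]$ meet outside $T_a$, then they have the same final germ and we are done. Otherwise take $\Delta$ from Lemma~\ref{diagram}.

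Its angles along $\beta$ are less than $2\pi$, so $\beta=[\bar x,\bar y]$. At a point of $\beta$, the link of $\Delta$ does not pass through the link of $T_a$ except at its ends, since that would violate the angle bounds. By (b), $\psi$ changes by a bounded amount as we pass through the cells of $\Delta$ around any point of $\beta$.

It therefore suffices to cut $\beta$ into boundedly many pieces of the following kinds, with collars taken in $\Delta$:
\begin{itemize}
\item pieces of bounded length;
\item pieces along which the chambers are squares;
\item periodic pieces.
\end{itemize}
Indeed, the centres along a piece of the second kind lie in a coset $gA_{\{s\}^\perp}$ with $gsg^{-1}=a$. Those along a periodic piece lie in one strip of some $R_\tau$ with $\tau\perp a$, and $\langle\tau\rangle$ acts cofinitely on the centres of this strip. Such sets of centres are bounded in $\C a$ by $(\dagger)$, and are coned off in $\C a^\perp$.

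If $[x,y]$ is short, so is $\beta$. Otherwise, boundedly many points of the interior, the top and the base have positive excess. Cut $\beta$ at their closest points in $\Delta$. Over each remaining open interval, the perpendiculars to $\beta$ avoid these points and the sides, so they reach the top. They sweep out a flat trapezoid. We consider one such trapezoid, and may discard bounded intervals at the ends of its base.

\smallskip\noindent\textbf{The top lies in a standard tree $T_b$.} The top and base consist of mirror edges, so the trapezoid is tiled by chambers, all of one kind. If they are squares, we are done. Suppose they are triangles.

If the top is not parallel to the base, their angle is at least $\pi/m$. The trapezoid then contains the triangle required by Lemma~\ref{isosceles}. If they are parallel, the images of the rectangle under $1,b,ba,bab,\dots$ stack up to form a flat half-strip, and Lemma~\ref{isosceles} applies again.

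\smallskip\noindent\textbf{The top is generic in an exotic region $E$.} Let $D'=gD_Z$ contain $E$, where $Z$ is a Euclidean triangle. Suppose first that $T_a$ misses $D'$. Exposed segments of $D'$ consist of spokes, and so have length at most $2$. Let $x'$ and $y'$ be the last points of $[x,\bar x]$ and $[y,\bar y]$ in $D'$. Apply Corollary~\ref{exposed} for $D'$ along the three segments joining $x',\bar x,\bar y,y'$. This bounds $d(x',y')$, and hence the length of $\beta$.

Now suppose that $T_a$ meets $D'$. Then $a$ preserves $D'$, so the projection to $D'$ maps $T_a$ into itself. Hence the points of $T_a$ closest to points of $D'$ lie in $D'$, and so the trapezoid lies in $D'$. Extend the field of $E$ from the top to a constant field $\xi$ on the trapezoid.

Consider the points of the base from which the ray rising to the left at angle $\pi/m$ misses the top. They form an initial interval. The isosceles triangle over this interval lies in the trapezoid, so Lemma~\ref{isosceles} applies to it. The same holds at the right-hand end.

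Every wall crossing the remaining middle interval reaches the top. It is therefore parallel to $\xi$, or light and co-oriented by $\xi$. By Lemma~\ref{oblique}, the middle interval is periodic or has bounded length.
\end{proof}

It follows that all the maps $\pi_U$ are coarsely Lipschitz on the Cayley graph of $A$. For types 2 and 3, the geodesic $[g,gs]$ is short and misses $R_U$, unless $U=gsg^{-1}$. In that case both ends lie in $P_U$ and differ by the twist.

\subsection{Projections of product regions}

\begin{prop}\label{bounded}
If $U\notin\fA_V$, then $\pi_U(P_V)$ is bounded.
\end{prop}

\begin{proof}
We may assume that $U\neq S$. If $R_U$ and $R_V$ are disjoint, we apply Proposition~\ref{miss}. So suppose that they meet.

\smallskip\noindent\textbf{Case 1: $R_U=\{v\}$.} Then $R_V$ is exotic or a standard tree, and $\pi_U(P_V)$ is close to the image of the link of $v$ in $R_V$. If $R_V$ is exotic, this link has diameter $\pi$. If $R_V=T_b$, then $z_v$ is active, so $U=z_v^\perp$. The image of the link is then close to the coned-off set $P^U_b$.

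\smallskip
In the next two cases it suffices to bound $\pi_U(R_U\cap R_V)$. Indeed, Proposition~\ref{miss} applies along a shortest geodesic from a point of $R_V$ to this intersection. In particular we may assume that $R_V$ is not a point. Note also that an exotic region in $gD_Z$ has bounded intersection with every product, and with every exotic region not contained in $gD_Z$. This is because the intersection lies in a translate of $D_{Z'}$ with $Z'\subsetneq Z$.

\smallskip\noindent\textbf{Case 2: $U=[g,X]$ is free.} Suppose that $R_V=T_b$. Then $b=hsh^{-1}$ with $h\in P_U$ and $s\in X\cup X^\perp$. Since $U$ is not active, $s\in X$. So $T_b\cap R_U$ projects to a point of $D_X$.

If $V$ is free, we may write $V=[g,X']$ with the same $g$. The intersection projects to $D_{X''}$, where $X''=X\cap(X'\cup X'^\perp)$. If $X''=X$, then $X$ lies in $X'$ or in $X'^\perp$, as it spans no edge, and $U$ would be active. So $X''\subsetneq X$ and the image is bounded.

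\smallskip\noindent\textbf{Case 3: $R_U=R_\tau$.} Suppose that $R_V=T_b$. If $b\perp\tau$, then $U=\tau^\perp$, and the intersection projects to a point of $\T$. Otherwise no segment of the intersection is parallel to the field. Lemma~\ref{oblique} then bounds its image, as in the proof of Proposition~\ref{miss}.

Suppose that $R_V=R_{\tau'}$ lies in the same $gD_Z$. It suffices to bound the image of the part of a generic segment of $R_{\tau'}$ that lies in $R_\tau$. If this part is long, it crosses walls of every family, and its gallery is admissible for both fields. So no wall direction lies strictly between the two fields. Since $\tau\ne\tau'$, the regions are adjacent. Then $U=\tau^\perp$, and $P_\tau\cap P_{\tau'}$ is coned off.

\smallskip\noindent\textbf{Case 4: $U=a^\perp$.} Suppose that $R_V$ is a product. Then $a$ preserves it, so it projects into $R_V\cap T_a$. All dihedral vertices of this subtree have label $2$, so its image is bounded. In the other cases, the segments of $T_b$ or the generic segments that we use meet $T_a$ in at most one point. We apply Proposition~\ref{miss} on each side of that point.

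\smallskip\noindent\textbf{Case 5: $U=a$.} As $a$ is not active, $R_V$ is neither a dihedral vertex nor a product. If $R_V=T_b$, the two trees meet at a vertex $v$ of label at least $3$. Proposition~\ref{miss} lets us move each point of $P_b$ to a point of $T_b$ near $v$. We conclude by (a) and (c).

If $R_V$ is exotic, a generic segment crosses $T_a$ at most once. The side that it crosses is not parallel to the field, so it is light. Hence $\pi_a$ changes by a bounded amount at the crossing, and Proposition~\ref{miss} applies on both sides.
\end{proof}

\subsection{Hyperbolicity and bounded geodesic images}
Let $\widehat D$ be the graph whose vertices are the points of $D$, two being adjacent if they are at distance at most $1$ or lie in a common region. The inclusion of $A$, and the principle stated at the start of this section, give equivariant coarsely Lipschitz maps between $\C S$ and $\widehat D$ in both directions. They are inverse quasi-isometries.

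\begin{prop}\label{top}
Condition (I) of Theorem~\ref{criterion} holds for $A$.
\end{prop}

\begin{proof}
We use \cite[Proposition 3.1]{Bow2}. Suppose that each pair of vertices in a graph is joined by a chosen connected subgraph, that these subgraphs form uniformly slim triangles, and that they are bounded for adjacent pairs. Then the graph is hyperbolic, and the subgraphs are Hausdorff close to geodesics. We choose the geodesics of $D$. They are bounded for adjacent pairs because regions are convex.

\smallskip\noindent\textbf{Slimness.} Delete the common initial segments from the sides of a geodesic triangle. Unless only a point remains, the result bounds a reduced diagram $\Delta$ homeomorphic to a disc. By Gauss--Bonnet, at most $\pi/\varepsilon$ interior points have positive excess. Fix a side $\alpha$. Let $\Sigma$ be the union of these points and the other two sides, and put $h=d_\Delta(\cdot,\alpha)$.

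Let $p$ be an interior point of $\alpha$, or a point of $\Sigma$ in the interior of $\Delta$. There is a geodesic $c$ issuing from $p$ with $h(c(t))=h(p)+t$. In the first case it bisects the angle at $p$. In the second it prolongs the shortest geodesic from $\alpha$ to $p$. Extend $c$ until the first time $t$ at which $c(t)$ is at distance $t$ from some $p'\in\Sigma-\{p\}$.

The open ball of radius $t$ about $c(t)$ misses $\alpha\cup\Sigma$, so it is a round flat disc. By Proposition~\ref{discs}, $p$ and $p'$ are close in $\widehat D$. Moreover $h(p')\ge h(c(t))-t=h(p)$. Equality would place $p'$ on the shortest geodesic from $c(t)$ to $\alpha$, forcing $p'=p$. So $h(p')>h(p)$.

Starting from any point of $\alpha$ and iterating, we therefore reach another side in at most $\pi/\varepsilon+1$ steps. This proves slimness.

\smallskip\noindent\textbf{BGI.} Suppose that a geodesic of $\widehat D$ from $x$ to $y$ is far from $R_U$. The segments $[x,\bar x]$ and $[y,\bar y]$ are close to geodesics of $\widehat D$. By hyperbolicity, they contain points $x'$ and $y'$ that are joined by a path of bounded length staying at distance at least $3$ from $R_U$.

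Each edge of this path comes from a short segment or a region that misses $R_U$. So $d_U(x',y')$ is bounded, by Proposition~\ref{miss}. Finally, $\pi_U(x)=\pi_U(x')$ and $\pi_U(y)=\pi_U(y')$.
\end{proof}

\begin{prop}\label{local}
Condition (III) of Theorem~\ref{criterion} holds for $A$.
\end{prop}

\begin{proof}
By Lemma~\ref{product}, it remains to put an HHS structure on each $F_W$. We use induction on the height of $W$. Twists are immediate.

For other $W$ and $U\nest W$, the map $\pi_U|_{P_W}$ descends to a coarsely Lipschitz map on $F_W$, by $(\dagger)$. We apply Theorem~\ref{criterion} to $F_W$, the index set $\fS_W$, and the sets $P^W_U$. There are no orthogonal pairs, and the cone-off is $\C W$.

Condition (II) is Proposition~\ref{bounded}. The map $f_U$ induces an $H_U$-equivariant quasi-isometry $P^W_U\to F_U$, so (III) holds by induction. For (IV), it is enough that $P_U\cap P_V\cap P_W\ne\emptyset$ when $U\pnest V\pnest W$, as this set is $H_U$-invariant. Here $V$ is free, so $P_V$ is one orbit of $H_V\times H_{V^\perp}$. Its subsets $P_V\cap P_W$ and $P_V\cap P_U$ are invariant under $H_V$ and $H_{V^\perp}$ respectively, so they meet.

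It remains to prove BGI for $U\pnest W$ and $x,y\in P_W$. If $W=z_v^\perp$, then $U$ is a standard twist. By Proposition~\ref{miss} and (c), $\pi_U$ is close to $\psi$ on $P_W$. Since $\psi$ is defined by projection to a quasiconvex subset of the hyperbolic graph $F_W$, BGI holds.

Otherwise, let $\T_W$ be the tree $T_a$, $\T$ or $D_X$, according as $W$ is $a^\perp$, $\tau^\perp$ or $[g,X]$. As for $\widehat D$, the graph $\C W$ is equivariantly quasi-isometric to the cone-off of $\T_W$ along the subtrees of its proper subdomains. So the geodesic $\gamma\subset\T_W$ between the images of $x$ and $y$ is close to a geodesic of $\C W$.

Suppose that $\gamma$ is far from $\rho^U_W$ in $\C W$. By Proposition~\ref{bounded}, it is also far from $\pi_W(R_U)$. We join $x$ to $y$ outside $R_U$ as follows.
\begin{itemize}
\item If $W=a^\perp$, use $\gamma$ and two spokes.
\item If $W$ is free, use a horizontal segment over $\gamma$ and a vertical segment near an end of $\gamma$, both in standard trees, together with short segments.
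\item If $W=\tau^\perp$ and $U$ is exotic, use $[x,y]$.
\item If $W=\tau^\perp$ and $U$ is standard, extend $\gamma$ to a line $\ell$ avoiding the vertex of $\T$ fixed by $U$. This is possible because $\T$ has infinite valence. Use short and generic segments in $\R\times\ell$.
\end{itemize}
In each case, Proposition~\ref{miss} bounds $d_U(x,y)$.
\end{proof}

\subsection{Obtaining hierarchical hyperbolicity}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{criterion} to the Cayley graph of $A$, with the index set of Lemma~\ref{ranktwo}. Conditions (I), (II) and (III) are Propositions~\ref{top}, \ref{bounded} and~\ref{local}, and condition (IV) is Lemma~\ref{product}. The structure is equivariant and has finitely many orbits of domains. So $A$ is an HHG.

For colourability, choose a torsion-free normal subgroup of finite index in the Coxeter group of $\Gamma$, using Selberg's lemma. Let $A_0$ be its preimage in $A$. The $A_0$-orbits form a finite partition of $\fS$ preserved by $A$. Domains in one orbit have equal height, so they are not properly nested. If two of them are orthogonal, then $t\perp gt$ for some $g\in A_0$ and some twist $t$, which must be standard or exotic.

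In the standard case, the two twists are $hsh^{-1}$ and $hs'h^{-1}$ with $m_{ss'}=2$, and they agree modulo $A_0$. So $s^{-1}s'\in A_0$. This is impossible, since its image in the Coxeter group has order $2$.

In the exotic case, identify each chamber with the model triangle. The fields on $R_t$ and on its translates then lie in one orbit of the dihedral group of order $2m$ generated by the linear reflections in the sides. Wall directions at angle $\pi/m$ lie in different orbits, so $R_t$ and $gR_t$ are not adjacent. Thus each $A_0$-orbit consists of pairwise transverse domains.
\end{proof}

Corollary~\ref{consequences} now follows from the results cited in its statement.

\begin{proof}[Proof of Corollary~\ref{curve}]
Every twist is equal or adjacent to a standard twist. For fixed $g$, the twists $gsg^{-1}$ lie in one component of $Y_\Gamma$, because $\Gamma$ is connected. The families for $g$ and $gs$ share a twist, so $Y_\Gamma$ is connected.

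The action on $Y_\Gamma$ is cocompact, and its vertex stabilisers $G_t$ have bounded orbits in $\C S$. Conversely, an orbit map to $Y_\Gamma$ is bounded on each $P_t$. It is also bounded on each $P_{[g,X]}$, since the horizontal and vertical slices of that set lie in sets $P_t$. So $Y_\Gamma$ is equivariantly quasi-isometric to $\C S$. The latter is hyperbolic, and an HHG acts acylindrically on its maximal hyperbolic space \cite[Theorem K]{BHS1}.
\end{proof}

\end{document}
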